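\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Iprod}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\norminf}[1]{\lVert #1\rVert_{\infty}}
\newcommand{\normtwo}[1]{\lVert #1\rVert_{2}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\ind}{\mathrm{ind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\numberwithin{equation}{section}

\begin{document}

\title{\bf Lifting Linear Programming Solutions to Sums-of-Squares, and the
  Kesten-Stigum Bound}
\author{Claude}
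\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solution of a Sherali-Adams relaxation is a consistent family of local
distributions. A solution of the Lasserre/Sums-of-Squares (SOS) relaxation
must also satisfy a global positivity condition. We show that on graphs of
bounded degree the global condition comes for free, up to an arbitrarily small
error, whenever distant variables are independent. We deduce that on every
graph of high girth, every solution of the basic linear program that satisfies
the Kesten-Stigum bound lifts to every constant degree of SOS, again up to an
arbitrarily small error. As a corollary, on random regular graphs no constant
degree of SOS improves the eigenvalue bounds for maximum cut, maximum $q$-cut
or independent set by more than an integer rounding term. For example,
constant-degree SOS certifies that a random $D$-regular graph is far from
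$3$-colourable if and only if $D\geq 15$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The Sherali-Adams (SA) and Sums-of-Squares (SOS) hierarchies are the standard
ways of strengthening a linear or a semidefinite relaxation, and lower bounds
for them are proved in very different ways. A solution for SA can be checked
one small set of variables at a time. On a graph that is locally a tree, one
can often obtain it by running a Markov chain along the
edges~\cite{FK07,CMM09}. A solution for SOS must also make one large matrix
positive semidefinite. For random instances, proving this usually takes a long
analysis of dependent random matrices, as in the method of
pseudo-calibration~\cite{BHKKMP19}.

There is one important problem for which the second task reduces to the first.
Atserias and Fijalkow~\cite{AF23} proved that, for graph isomorphism, SOS is no
stronger than SA up to a constant factor in the degree. Their proof goes
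through counting logic, and they asked for a direct way of turning solutions of
the linear programs into solutions of the semidefinite ones. Roberson and
Seppelt~\cite{RS24} later found the optimal factor. Both arguments depend on
the special structure of the isomorphism problem, and for constraint
satisfaction problems the collapse is false: for maximum cut, SA of degree
$n^{\delta}$ can be far weaker than SOS of degree two~\cite{CMM09}. It is known
that SA of high degree recovers some spectral arguments~\cite{OS21,HST20}. What
has been missing is a general criterion that tells \emph{which} solutions of a
linear program survive in the SOS hierarchy.

We give such a criterion for sparse instances. It requires neither symmetry
nor randomness, and it leads to sharp lower bounds for every constant degree of
SOS on sparse random graphs.

\subsection{Finitely dependent solutions}

Suppose that the variables are the vertices of a graph of bounded degree, and
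that we are given an SA solution under which non-adjacent sets of variables are
independent. Our first result is that if the level of the solution is a large
enough constant, then it becomes an SOS solution of degree $2d$ after we mix
into it, with weight $\epsilon$, a suitable \emph{genuine} distribution on
assignments. The level depends only on $d$, on $\epsilon$ and on the degree of
the graph. In this sense SOS collapses to SA on finitely dependent solutions,
for every constraint system.

The moment matrix of the given solution need not be positive semidefinite, and
we do not try to correct it explicitly. We argue on the dual side. An SOS proof
of a bound on a bounded objective function is a sum of squares that is bounded
on the Boolean cube. We show that this boundedness prevents the proof from
concentrating on the negative eigenvectors. To do so we sort the monomials by
the way their variables group into clusters, much as one separates the channels
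of an $N$-body Schr\"odinger operator~\cite{CFKS87}. On well-separated
monomials the moment matrix is a sum of tensor powers of one matrix. The
negative part of that matrix has a tiny diagonal, and Grothendieck's inequality
shows that a bounded polynomial cannot see it. This is the subject of
Section~\ref{sec:lifting}.

\subsection{The Kesten-Stigum bound}

A solution of the basic linear program assigns a distribution to each edge, and
these distributions define a Markov random field on each subtree. If the number
of paths of length $\ell$ from a vertex grows like $\beta^\ell$, and
correlations along them decay like $\theta^\ell$, then the \emph{Kesten-Stigum
bound}~\cite{KS66} is the inequality $\beta\theta^2\leq 1$. Statistical physics
predicts that it marks the range in which efficient algorithms cannot tell a
sparse random instance from a planted one~\cite{DKMZ11}. This prediction has
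been supported by lower bounds for low-degree polynomials~\cite{HS17} and for
the local statistics hierarchy~\cite{BMR21}, whose semidefinite constraint has
degree two in the assignment variables. For SOS of higher degree, the
well-understood case is that of pairwise uniform predicates, in which the
correlations vanish altogether. There, even linear degree lower bounds are
known~\cite{BCK15,KMOW17}.

Our main result, proved in Section~\ref{sec:girth}, is that \emph{on every
graph of high enough girth, every solution of the basic linear program that
satisfies the Kesten-Stigum bound is, on each edge, within $\epsilon$ of an SOS
solution of degree $2d$}. The girth that is needed does not depend on the
number of vertices. The hypothesis can be checked on a tree, usually by
computing the eigenvalues of a matrix of constant size.

\subsection{Hierarchies on sparse random graphs}

In a random $D$-regular graph, the smallest eigenvalue certifies that no cut
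has more than a fraction $\frac12+\frac{\sqrt{D-1}}{D}+o(1)$ of the edges. For
large $D$ the true optimum is close to $\frac12+\frac{0.763}{\sqrt
D}$~\cite{DMS17}. It is a well-known question whether any constant degree of
SOS does better than the eigenvalue, for this problem and for colourings and
independent sets.

Degree two does not~\cite{MS16,BKM19}. For maximum cut and large $D$, Mohanty,
Raghavendra and Xu~\cite{MRX20} extended this to degree four. Higher degrees
were reached for the Sherrington-Kirkpatrick model~\cite{GJJPR20}, which is the
dense analogue, but that proof does not apply to sparse graphs. For independent
sets there are lower bounds at higher degrees when the average degree is at
least polylogarithmic~\cite{JPRTX21}, and when it is a large
constant~\cite{KPX24}. These fall short of the eigenvalue bound by a factor
that grows with the degree of the proof. Bandeira, Banks, Kunisky, Moore and
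Wein~\cite{BBKMW21} conjectured that the eigenvalue bounds for cuts and
colourings are essentially the best that can be certified efficiently. Their
evidence comes from planting an \emph{equitable} partition, and we use the same
planted structure. Equitable partitions are also what the first level of SA
computes for graph isomorphism~\cite{Tinhofer86}.

In Section~\ref{sec:random} we answer the question for all constant degrees.
Let $\rho=2\sqrt{D-1}$. For every fixed $D\geq3$ and every fixed degree, the
SOS value of maximum cut on a random $D$-regular graph lies, up to $o(1)$,
between
\begin{equation}
\frac1D\Big\lfloor\frac{D+\rho}{2}\Big\rfloor
\quad\text{ and }\quad
\frac1D\cdot\frac{D+\rho}{2}=\frac12+\frac{\sqrt{D-1}}{D}.
\end{equation}
For independent set it lies between $\lfloor\rho\rfloor/(D+\lfloor\rho\rfloor)$
and $\rho/(D+\rho)$. The two ends coincide for infinitely many $D$, and then
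all constant degrees have the same limiting value as degree two. We prove the
corresponding result for maximum $q$-cut, and we show that the SOS value of
maximum $3$-cut tends to $1$ exactly when $D\leq14$. The lower bounds hold for
all regular graphs with few short cycles, so they also apply to explicit
Ramanujan graphs of large girth. For Erd\H{o}s-R\'enyi graphs, we show that SOS
believes in every partition of the block model type up to the Kesten-Stigum
bound.

The method has two limits. It applies to constant degree, or to degree that
grows very slowly, and not to degree $n^{\delta}$. It also matches edge
marginals only up to $\epsilon$. For colourings, therefore, we rule out proofs
that a constant fraction of the edges must be monochromatic, but not proofs
that at least one edge must be.

\section{Preliminaries}\label{sec:preliminaries}

We write $[n]$ for $\{1,\ldots,n\}$. Two distributions are \emph{within
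$\epsilon$} of each other if their total variation distance is at most
$\epsilon$.

\paragraph{Matrices and graphs}

The operator norm of a matrix $N$ is $\norm{N}$, and $\Iprod{Q}{W}$ is the
entrywise inner product. The \emph{negative part} of a symmetric matrix $N$ is
the positive semidefinite matrix $N_-$ obtained by applying
$\lambda\mapsto\max\{-\lambda,0\}$ to its eigenvalues. Paths have no repeated
vertices, and their length is their number of edges. The distance between two
sets of vertices is the least distance between their elements. It is infinite
if one of the sets is empty. The diameter of a set is measured in the ambient
graph.

We use three classical inequalities. The first is Markov's: if a polynomial $F$
of degree at most $d$ satisfies $|F|\leq1$ on $[0,1]$, then $|F'(0)|\leq2d^2$.
The second is the Schur test: if $N$ is symmetric and $\omega$ is a positive
vector, then $\norm{N}\leq\max_i\sum_j|N(i,j)|\,\omega(j)/\omega(i)$. The third
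is the positive semidefinite case of Grothendieck's inequality.

\begin{fact}[see \cite{Nesterov98}]\label{fact:grothendieck}
Let $Q,W\in\reals^{J\times J}$ be positive semidefinite, and let all diagonal
entries of $W$ be at most $\eta$. Then
$\Iprod{Q}{W}\leq\frac{\pi}{2}\,\eta\,\max\{\xi^TQ\xi:\xi\in\{-1,1\}^J\}$.
\end{fact}

\paragraph{Pseudoexpectations}

Let $V$ be a finite set. A function on $[q]^V$ has \emph{degree at most $d$} if
it is a sum of functions that depend on at most $d$ coordinates each. A
\emph{pseudoexpectation of degree $2d$} is a linear functional $\pE$ on the
functions of degree at most $2d$ such that $\pE[1]=1$, and $\pE[F^2]\geq0$ for
every $F$ of degree at most $d$. These are the solutions of the Lasserre
relaxation. If $\pE[F]\geq c$, then there is no degree-$2d$ SOS proof of an
upper bound on $F$ that is smaller than $c$. Other conventions, such as that
of~\cite{AF23}, change the degree by an additive constant, which does not
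matter here.

A non-negative function of $d$ coordinates is a square. Hence $\pE$ induces a
probability distribution, its \emph{marginal}, on any $d$ coordinates. If
$\Phi:[q]^V\to[q']^{V'}$ is a map each of whose output coordinates depends on
at most $k$ input coordinates, and $\pE$ has degree $2dk$, then
$F\mapsto\pE[F\circ\Phi]$ is a pseudoexpectation of degree $2d$.

\paragraph{Local solutions}

A \emph{local solution} $\mu$ on a graph $G=(V,E)$, with alphabet $[q]$,
consists of a distribution $\mu_v$ on $[q]$ for each vertex and a distribution
$\mu_{uv}$ on $[q]^2$, with marginals $\mu_u$ and $\mu_v$, for each edge. In
other words, it is a feasible point of the basic linear program. On each
subtree of $G$ it defines a \emph{Markov field} $(X_v)$: sample $X_o$ from
$\mu_o$ at a root $o$, and sample each child given its parent according to the
edge between them. The law of the field does not depend on the root, and it is
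compatible with passing to smaller subtrees.

For a path $P$ from $u$ to $v$, and for $a$ and $b$ in the supports of $\mu_u$
and $\mu_v$, let
\begin{equation}
K_P(a,b)=\Pr[X_v=b\mid X_u=a]-\mu_v(b),\qquad
|K_P|=\max_a\sum_b|K_P(a,b)|,
\end{equation}
where $X$ is the Markov field on $P$. The rows of $K_P$ sum to zero, we have
$|K_P|\leq2$, and $K_P$ is the product of the matrices $K_e$ of the edges of
$P$.

\paragraph{Boolean polynomials}

For variables $x\in\{-1,1\}^I$ and $S\subseteq I$, let
$x_S=\prod_{i\in S}x_i$. Polynomials are always multilinear, and products are
reduced with $x_i^2=1$. We allow polynomials $f=\sum_Sf_Sx_S$ whose
coefficients lie in a Euclidean space, with norm $|\cdot|$. We write
\begin{equation}
\norminf{f}=\max_x|f(x)|,\qquad \normtwo{f}^2=\sum_S|f_S|^2,\qquad
\partial_Uf=\sum_{S\supseteq U}f_S\,x_{S\setminus U}.
\end{equation}
By Parseval's identity, $\normtwo{f}\leq\norminf{f}$. If $\Gamma$ is a matrix
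indexed by sets, then $\Iprod{f}{\Gamma f}$ stands for
$\sum_{S,T}\Gamma(S,T)\Iprod{f_S}{f_T}$.

\paragraph{Cumulants and Wick polynomials}

A \emph{functional of degree $2d$} is a linear map $L$ from the real
polynomials of degree at most $2d$ to $\reals$ with $L(1)=1$. No positivity is
assumed. The \emph{cumulant} $\kappa$ of a list of at most $2d$ variables,
possibly with repetitions, is defined recursively by
\begin{equation}\label{eqn:cumulants}
L(x_{i_1}\cdots x_{i_k})=\sum_{\mathcal{P}}\prod_{B\in\mathcal{P}}
\kappa(x_{i_j}:j\in B),
\end{equation}
where $\mathcal{P}$ ranges over the partitions of $[k]$. We write $\kappa(U)$
when the list enumerates a set $U$, and $\kappa(A,B)$ when it enumerates $A$
followed by $B$. The numbers $\kappa(U)$ with $1\leq|U|\leq2d$ can be
prescribed freely, and they determine $L$. If the variables of a list split
into two non-empty sets that are independent, in the sense that $L$ is
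multiplicative across them, then the cumulant of the list is zero.

For $|S|\leq d$, the \emph{Wick polynomial} $\phi_S$ is defined recursively by
$x_S=\sum_{T\subseteq S}L(x_{S\setminus T})\phi_T$. It has degree $|S|$ and
involves only the variables in $S$. Every $f$ of degree at most $d$ satisfies
$f=\sum_SL(\partial_Sf)\phi_S$. We call
$w=\sum_SL(\partial_Sf)\,x_S$ the \emph{Wick transform} of $f$, and
$\Gamma(S,T)=L(\phi_S\phi_T)$, for $|S|,|T|\leq d$, the \emph{Gram matrix} of
$L$. Thus
\begin{equation}\label{eqn:gram}
L(|f|^2)=\Iprod{w}{\Gamma w}.
\end{equation}
The following is the classical diagram formula~\cite{LS59}. Related expansions
of pseudomoments appear in~\cite{Kunisky20}.

\begin{fact}\label{fact:diagram}
For $|S|,|T|\leq d$ we have
\begin{equation}\label{eqn:diagram}
\Gamma(S,T)=\sum_{k=0}^d\frac1{k!}
\sum_{(A_1,\ldots,A_k)}\ \sum_{(B_1,\ldots,B_k)}\ \prod_{j=1}^k\kappa(A_j,B_j),
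\end{equation}
where the inner sums range over the ordered partitions of $S$ and of $T$ into
$k$ non-empty sets. Moreover, the Wick transform of $f$ is
$w=\exp\big(\sum_{1\leq|U|\leq d}\kappa(U)\partial_U\big)f$.
\end{fact}

\begin{proof}
Take commuting variables $s_i$ and $t_i$ with $s_i^2=t_i^2=0$, and discard all
terms of degree more than $d$ in $s$ or in $t$. Let
$Z(s,t)=\sum_{A,B}L(x_Ax_B)s_At_B$. By~\eqref{eqn:cumulants}, the coefficients
of $\log Z$ are the numbers $\kappa(A,B)$. By definition,
$\sum_S\phi_Ss_S=(\sum_Sx_Ss_S)/Z(s,0)$. Hence
\begin{equation}
\sum_{S,T}\Gamma(S,T)s_St_T=\frac{Z(s,t)}{Z(s,0)Z(0,t)}
=\exp\Big(\sum_{A,B\neq\emptyset}\kappa(A,B)s_At_B\Big),
\end{equation}
which is~\eqref{eqn:diagram}. For the second statement, note that
$w=\sum_UL(x_U)\partial_Uf$. The operators $\partial_{\{i\}}$ commute and have
square zero, so they can be substituted for the $s_i$ in $Z(s,0)$.
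\end{proof}

\section{Lifting Finitely Dependent Solutions}\label{sec:lifting}

In this section we show that local positivity implies global positivity, up to
a small correction, when non-adjacent variables are independent.

\begin{theorem}\label{thm:lifting}
For all positive integers $d$ and $\Delta$ and every $\epsilon>0$ there is an
integer $r$ with the following property. Let $H$ be a graph on $I$ of maximum
degree at most $\Delta$, and let $L$ be a functional of degree $2d$ on the
variables $(x_i)_{i\in I}$ such that:
\begin{enumerate}\itemsep=0pt
\item $L(x_Ux_W)=L(x_U)L(x_W)$ whenever $\dist(U,W)\geq2$ and
  $|U|+|W|\leq2d$,
\item $L(f^2)\geq0$ for every $f$ of degree at most $d$ whose variables lie in
  a ball of radius $r$ of $H$.
\end{enumerate}
Then there is a probability distribution $\nu$ on $\{-1,1\}^I$ such that
$(L+\epsilon\,\E_\nu)/(1+\epsilon)$ is a pseudoexpectation of degree $2d$.
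\end{theorem}

Condition~2 holds for every SA solution whose level is at least the size of the
balls, which is a constant. For the rest of the section we fix $H$ and $L$ as
in the theorem. We assume that $r\geq2d$, and we choose $r$ in
Subsection~\ref{subsec:prooflifting}.

\subsection{Derivatives of bounded polynomials}

The first lemma says that a bounded polynomial cannot react strongly to many
local perturbations at once.

\begin{lemma}\label{lem:derivatives}
Let $\mathcal{U}$ be a family of non-empty subsets of $I$, each of which meets
at most $M$ members of $\mathcal{U}$. For every $f$ of degree at most $d$,
every $x\in\{-1,1\}^I$ and every $\xi\in[-1,1]^{\mathcal{U}}$,
\begin{equation}
\Big|\sum_{U\in\mathcal{U}}\xi_U\,\partial_Uf(x)\Big|\leq4d^2M\norminf{f}.
\end{equation}
\end{lemma}

\begin{proof}
By taking inner products with a unit vector, we may assume that $f$ is
real-valued. A greedy colouring splits $\mathcal{U}$ into $M$ families of
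pairwise disjoint sets, so we may also assume that $M=1$.

Fix a distribution $\pi_U$ on $\{-1,1\}^U$ for each $U\in\mathcal{U}$. Starting
from $x$, resample each block $U$ from $\pi_U$ with probability $t$,
independently, and let $F(t)$ be the expected value of $f$. A monomial of $f$
meets at most $d$ blocks, so $F$ is a polynomial of degree at most $d$. It is
bounded by $\norminf{f}$ on $[0,1]$. Let $x^{U,y}$ be $x$ with the block $U$
replaced by $y$. By Markov's inequality,
\begin{equation}
\Big|\sum_U\big(\E_{y\sim\pi_U}f(x^{U,y})-f(x)\big)\Big|=|F'(0)|
\leq2d^2\norminf{f}.
\end{equation}
Apply this once with every $\pi_U$ uniform, and once with $\pi_U$ having
density $1+\xi_Uy_U$ with respect to the uniform distribution. For uniform $y$
we have $\E_y[y_Uf(x^{U,y})]=\partial_Uf(x)$. Hence the difference of the two
sums is $\sum_U\xi_U\partial_Uf(x)$.
\end{proof}

\begin{lemma}\label{lem:bounded}
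There is a number $\Lambda\geq1$, depending only on $d$ and $\Delta$, such
that:
\begin{enumerate}\itemsep=0pt
\item $\kappa(U)=0$ unless $U$ is connected in $H$, and $\kappa(A,B)=0$ unless
  $A\cup B$ is,
\item if $\Gamma(S,T)\neq0$, then every point of $T$ is within distance $2d$
  of $S$,
\item $\norm{\Gamma}\leq\Lambda$,
\item the Wick transform $w$ of any $f$ of degree at most $d$ satisfies
  $\norminf{w}\leq\Lambda\norminf{f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~1 follows from condition~1 of the theorem. Part~2 follows from part~1
and~\eqref{eqn:diagram}.

Let $U$ be connected with $|U|\leq2d$, and split it into two sets $S$ and $T$
of size at most $d$. Condition~2 gives $L((x_S\pm x_T)^2)\geq0$, so
$|L(x_U)|\leq1$. By condition~1, the same bound holds for disconnected $U$.
Therefore all cumulants, and all entries of $\Gamma$, are bounded in terms of
$d$. By part~2, the number of non-zero entries in a row of $\Gamma$ is bounded
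in terms of $d$ and $\Delta$. This gives part~3.

A connected set of size at most $d$ meets a bounded number of other such sets.
By part~1 and Lemma~\ref{lem:derivatives}, the operator
$\sum_U\kappa(U)\partial_U$ increases the norm $\norminf{\cdot}$ of a
polynomial of degree at most $d$ by at most a factor that depends on $d$ and
$\Delta$. It also lowers the degree, so its exponential has at most $d+1$
non-zero terms. Part~4 now follows from Fact~\ref{fact:diagram}.
\end{proof}

For a positive integer $R$, let $\Cl_R$ be the family of non-empty subsets of
$I$ of size at most $d$ and diameter at most $R$. For $T\subseteq I$, let
$\Cl_R(T)$ consist of those $A\in\Cl_R$ with $\dist(A,T)>3R$. The next lemma is
the reason why a matrix with small diagonal is invisible to a bounded
polynomial.

\begin{lemma}\label{lem:invisible}
There is a number $M_R$, depending only on $d$, $\Delta$ and $R$, with the
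following property. Let $w$ have degree at most $d$, and let $W$ be a positive
semidefinite matrix indexed by $\Cl_R$ whose diagonal entries are at most
$\eta$. Then
\begin{equation}\label{eqn:invisible}
\sum_{T\subseteq I}\ \sum_{A,B\in\Cl_R(T)}W(A,B)\Iprod{w_{A\cup T}}{w_{B\cup T}}
\leq M_R\,\eta\,\norminf{w}^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $N(A)$ be the set of points outside $A$ that are within distance $3R$ of
$A$. For $\xi\in\{-1,1\}^{\Cl_R}$, consider the polynomial
\begin{equation}
w^\xi=\sum_{A\in\Cl_R}\xi_A\sum_{B\subseteq N(A)}(-1)^{|B|}\,x_B\,
\partial_{A\cup B}w.
\end{equation}
If $A\subseteq S$, then
$\sum_{B\subseteq N(A)}(-1)^{|B|}x_B\partial_{A\cup B}x_S$ equals
$x_{S\setminus A}$ when $S\cap N(A)=\emptyset$, and it is zero otherwise. So
the coefficient of $x_T$ in $w^\xi$ is $\sum_{A\in\Cl_R(T)}\xi_Aw_{A\cup T}$.

At a fixed point $x$, the value $w^\xi(x)$ has the form
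$\sum_U\xi'_U\partial_Uw(x)$. Here $|\xi'_U|\leq2^d$, and $U$ ranges over
non-empty sets of size at most $d$ and diameter at most $7R$.
Lemma~\ref{lem:derivatives} gives $\norminf{w^\xi}\leq M'\norminf{w}$, where
$M'$ depends only on $d$, $\Delta$ and $R$.

The left-hand side of~\eqref{eqn:invisible} is $\Iprod{Q}{W}$, where $Q$ is the
symmetric matrix that satisfies
\begin{equation}
\xi^TQ\xi=\sum_T\Big|\sum_{A\in\Cl_R(T)}\xi_Aw_{A\cup T}\Big|^2
\end{equation}
for all real $\xi$. This matrix is positive semidefinite. For sign vectors
$\xi$ we have $\xi^TQ\xi=\normtwo{w^\xi}^2\leq M'^2\norminf{w}^2$. The lemma
follows from Fact~\ref{fact:grothendieck}.
\end{proof}

\subsection{Clusters}

Let $\gamma_R$ be the principal submatrix of $\Gamma$ indexed by $\Cl_R$. Local
positivity does not make $\gamma_R$ positive semidefinite, but it makes the
diagonal of its negative part small. The argument is the usual one with local
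spectral measures (compare~\cite{FM17}).

\begin{lemma}\label{lem:negative}
For every $R$ and every $\eta>0$ there is an integer $r_0$, depending only on
$d$, $\Delta$, $R$ and $\eta$, such that if $r\geq r_0$, then all diagonal
entries of $(\gamma_R)_-$ are at most $\eta$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_R$. Its spectrum lies in $[-\Lambda,\Lambda]$. Let $\psi$
be the continuous function that is $1$ on $(-\infty,-\eta/2]$, is $0$ on
$[0,\infty)$, and is linear in between. Choose a polynomial $h$ with
$|h^2-\psi^2|\leq\eta/(2\Lambda)$ on $[-\Lambda,\Lambda]$. Let $t$ be its
degree, and put $r_0=R+2dt$.

Fix $A\in\Cl_R$. Let $e_A$ be its unit vector, and let $z=h(\gamma)e_A$. By
part~2 of Lemma~\ref{lem:bounded}, the vector $z$ is supported on sets that lie
in the ball of radius $r_0$ around a point of $A$. Condition~2, applied to
$f=\sum_Bz_B\phi_B$, gives $z^T\gamma z\geq0$. Let $\sigma$ be the spectral
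measure of $\gamma$ at $e_A$, which is a probability measure. Then
\begin{equation}
0\leq\int\lambda\,h(\lambda)^2\,d\sigma
\leq\int\lambda\,\psi(\lambda)^2\,d\sigma+\frac\eta2
\leq-\int_{\lambda\leq-\eta/2}|\lambda|\,d\sigma+\frac\eta2.
\end{equation}
Hence $\gamma_-(A,A)=\int_{\lambda<0}|\lambda|\,d\sigma\leq\eta/2+\eta/2$.
\end{proof}

A set $S$ of size at most $d$ is \emph{$R$-separated} if no two of its points
have their distance in the interval $(R,3R]$. On such a set, being within
distance $R$ is an equivalence relation, and we call its classes the
\emph{clusters} of $S$. They belong to $\Cl_R$, and they are at pairwise
distance more than $3R$. On separated sets the Gram matrix is a permanent.

\begin{lemma}\label{lem:permanent}
Let $R\geq4d$, and let $S$ and $T$ be $R$-separated, with clusters
$S_1,\ldots,S_k$ and $T_1,\ldots,T_l$. If $k\neq l$, then $\Gamma(S,T)=0$. If
$k=l$, then
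\begin{equation}
\Gamma(S,T)=\sum_{\sigma}\prod_{j=1}^k\gamma_R(S_j,T_{\sigma(j)}),
\end{equation}
where $\sigma$ ranges over the permutations of $[k]$.
\end{lemma}

\begin{proof}
Consider a non-zero term of~\eqref{eqn:diagram}. Each of its sets $A_j\cup B_j$
is connected, so it has diameter less than $2d$. Thus $A_j$ lies in one cluster
of $S$, the set $B_j$ lies in one cluster of $T$, and these two clusters are at
distance less than $2d$. No cluster of $S$ is this close to two clusters of
$T$, because those two would then be within distance $R+4d\leq3R$ of each
other. The same holds with $S$ and $T$ exchanged. So the term determines a
bijection $\sigma$ between the clusters. The terms that respect a given
$\sigma$ consist of an independent choice of paired partitions for each pair
$(S_j,T_{\sigma(j)})$. By~\eqref{eqn:diagram} again, they add up to
$\prod_j\Gamma(S_j,T_{\sigma(j)})$.
\end{proof}

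\subsection{Proof of Theorem~\ref{thm:lifting}}\label{subsec:prooflifting}

We choose the parameters in the following order. Take an integer $J$ with
$2d\Lambda^3/\sqrt J\leq\epsilon/2$, and let $R_j=4d\cdot3^j$ for $j\in[J]$.
Take $\eta>0$ with $\Lambda^{d+2}M_{R_j}\eta\leq\epsilon/2$ for all $j\in[J]$.
Finally, take $r\geq2d$ large enough for Lemma~\ref{lem:negative} to apply to
$\eta$ and to every $R_j$. All of these depend only on $d$, $\Delta$ and
$\epsilon$.

\begin{claim}\label{claim:dual}
Every vector-valued polynomial $f$ of degree at most $d$ satisfies
$L(|f|^2)\geq-\epsilon\norminf{f}^2$.
\end{claim}

\begin{proof}
We may assume that $\norminf{f}=1$. The Wick transform $w$ of $f$ then
satisfies $\normtwo{w}\leq\norminf{w}\leq\Lambda$.

The intervals $(R_j,3R_j]$ are pairwise disjoint. So a set of size at most $d$
fails to be $R_j$-separated for at most $d^2$ values of $j$. Consequently there
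is a scale $R=R_j$ at which the sets that are not $R$-separated contribute at
most $d^2\Lambda^2/J$ to $\normtwo{w}^2$. Let $w'$ be the part of $w$ that is
supported on $R$-separated sets. Then
\begin{equation}\label{eqn:discard}
\big|\Iprod{w}{\Gamma w}-\Iprod{w'}{\Gamma w'}\big|
\leq\norm{\Gamma}\,\normtwo{w-w'}\,\normtwo{w+w'}
\leq\frac{2d\Lambda^3}{\sqrt J}\leq\frac\epsilon2.
\end{equation}

Write $\gamma=\gamma_R$. For $0\leq k\leq d$, define a symmetric tensor $z_k$
on $\Cl_R^k$ as follows. If $A_1,\ldots,A_k$ are at pairwise distance more than
$3R$, then $z_k(A_1,\ldots,A_k)=w_{A_1\cup\cdots\cup A_k}$. All other entries
are zero. By Lemma~\ref{lem:permanent},
\begin{equation}
\Iprod{w'}{\Gamma w'}=\sum_{k=0}^d\frac1{k!}\Iprod{z_k}{\gamma^{\otimes k}z_k}.
\end{equation}
The term with $k=0$ is $|w_\emptyset|^2\geq0$. If a product of $k$ eigenvalues
of $\gamma$ is negative, then some factor $\lambda$ is negative, and the product
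is at least $-\Lambda^{k-1}|\lambda|$. Hence, for $k\geq1$,
\begin{equation}
\gamma^{\otimes k}\succeq-\Lambda^{k-1}\sum_{i=1}^k
\Id^{\otimes(i-1)}\otimes\gamma_-\otimes\Id^{\otimes(k-i)}.
\end{equation}
Since $z_k$ is symmetric, we get
\begin{equation}\label{eqn:oneslot}
\Iprod{w'}{\Gamma w'}\geq-\Lambda^d\sum_{k=1}^d\frac{1}{(k-1)!}
\Iprod{z_k}{(\gamma_-\otimes\Id^{\otimes(k-1)})z_k}.
\end{equation}
The last $k-1$ indices of a non-zero entry of $z_k$ list the clusters of an
$R$-separated set $T$, and each $T$ with $k-1$ clusters is listed in $(k-1)!$
ways. So the sum in~\eqref{eqn:oneslot} is the left-hand side
of~\eqref{eqn:invisible} for $W=\gamma_-$, restricted to $R$-separated $T$. The
contribution of every other $T$ to~\eqref{eqn:invisible} is non-negative,
because $\gamma_-\succeq0$. Lemmas~\ref{lem:invisible} and~\ref{lem:negative}
now give
\begin{equation}
\Iprod{w'}{\Gamma w'}\geq-\Lambda^dM_R\,\eta\,\Lambda^2\geq-\epsilon/2.
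\end{equation}
Together with~\eqref{eqn:gram} and~\eqref{eqn:discard}, this proves the claim.
\end{proof}

Let $Q$ be a positive semidefinite matrix of trace one that is indexed by the
sets of size at most $d$, and let $p_Q=\sum_{S,T}Q(S,T)x_Sx_T$. Then
$p_Q=|f|^2$ for a vector-valued $f$ of degree at most $d$. By
Claim~\ref{claim:dual},
\begin{equation}
\min_Q\max_\nu\ \big(L(p_Q)+\epsilon\,\E_\nu[p_Q]\big)\geq0,
\end{equation}
where $\nu$ ranges over the distributions on $\{-1,1\}^I$. Both domains are
compact and convex, and the expression is affine in each argument. By the
minimax theorem, a single $\nu$ works for all $Q$. For this $\nu$, the
functional $L+\epsilon\,\E_\nu$ is non-negative on all squares of polynomials
of degree at most $d$. This proves Theorem~\ref{thm:lifting}.

\section{Local Solutions on Graphs of High Girth}\label{sec:girth}

In this section we use Theorem~\ref{thm:lifting} to lift solutions of the basic
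linear program. Let $\beta,C\geq1$, and let $g$ be a positive integer. A local
solution on a graph $G$ satisfies the \emph{Kesten-Stigum bound with parameters
$(\beta,C,g)$} if $G$ has no cycle of length at most $g$ and, for every
$\ell\in[g]$:
\begin{enumerate}\itemsep=0pt
\item at most $C\beta^\ell$ paths of length $\ell$ start at any one vertex,
\item every path $P$ of length $\ell$ satisfies
  $|K_P|\leq C(\ell+1)^C\beta^{-\ell/2}$.
\end{enumerate}
Note that the critical rate of decay is allowed.

\begin{theorem}\label{thm:main}
For all integers $q,d\geq2$, all $\beta,C\geq1$ and every $\epsilon>0$ there is
an integer $g$ with the following property. Let $\mu$ be a local solution with
alphabet $[q]$ on a graph $G=(V,E)$, and suppose that it satisfies the
Kesten-Stigum bound with parameters $(\beta,C,g)$. Then there is a
pseudoexpectation of degree $2d$ on $[q]^V$ whose marginal on every edge $uv$
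is within $\epsilon$ of $\mu_{uv}$.
\end{theorem}

Constraints of higher arity fit this format through the incidence graph, where
the value of a constraint vertex is a tuple of values for its variables.

The plan is to delete from the Markov field all cumulants of long range. The
resulting functional is finitely dependent, and it makes sense on $G$. We then
show that, on a tree, the deletion changes the Gram matrix by little in
operator norm. This is the only place where the Kesten-Stigum bound is used.

\subsection{Cumulants on trees}

For a non-empty set $U$ of vertices of a tree, let $\ell(U)$ be the number of
edges of the smallest subtree that contains $U$.

\begin{lemma}\label{lem:treecumulant}
Let $X$ be the Markov field of a local solution on a tree. Suppose that
$0<\theta\leq1$, and that $|K_P|\leq C_1\theta^\ell$ for every $\ell$ and every
path $P$ of length $\ell$. Let $v_1,\ldots,v_k$ be vertices, not necessarily
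distinct, and let $h_1,\ldots,h_k$ be functions from $[q]$ to $[-1,1]$. Then
the joint cumulant of $h_1(X_{v_1}),\ldots,h_k(X_{v_k})$ is at most
$C_2\theta^{\ell(\{v_1,\ldots,v_k\})}$ in absolute value, where $C_2$ depends
only on $k$ and $C_1$.
\end{lemma}

\begin{proof}
Restrict to the smallest subtree that contains all the $v_j$, and root it at
$v_1$. Call a vertex \emph{key} if it is one of the $v_j$ or has degree at
least three. The key vertices cut the subtree into fewer than $2k$ paths. We
direct each such path $P$ away from the root, from $P^-$ to $P^+$. For real
parameters $t_P$, consider the signed measure
\begin{equation}
\mu_{v_1}(a_{v_1})\prod_P\big(\mu_{P^+}(a_{P^+})+t_PK_P(a_{P^-},a_{P^+})\big)
\end{equation}
on the values of the key vertices. It has total mass one, and it is the law of
$X$ when all $t_P$ equal $1$.

Each joint moment of the $h_j$ is a multilinear polynomial in the $t_P$. Its
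coefficient at $\prod_{P\in F}t_P$ is at most $\prod_{P\in F}|K_P|$ in absolute
value. So the joint cumulant is a polynomial of degree at most $k$ in each
$t_P$, and its coefficient at $\prod_Pt_P^{e_P}$ is at most
$c\prod_P|K_P|^{e_P}$ in absolute value, where $c$ depends only on $k$.

If $t_P=0$, then the measure is a product of two signed measures of mass one,
one on each side of $P$. Both sides contain some $v_j$, so the cumulant
vanishes. Hence only monomials with $e_P\geq1$ for all $P$ occur. Since
$|K_P|\leq2$, the cumulant is at most a constant times $\prod_P|K_P|$, and the
lemma follows.
\end{proof}

We will attach $m$ Boolean variables to each vertex. For a set $U$ of
variables, $\ell(U)$ refers to the set of vertices to which they are attached.
The next lemma is in the spirit of Haagerup's inequality for free
groups~\cite{Haagerup79}.

\begin{lemma}\label{lem:schur}
Let $T$ be a finite tree in which, for every $\ell$, at most $C\beta^\ell$
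paths of length $\ell$ start at any one vertex. Let $N$ be a symmetric matrix
indexed by the non-empty subsets of $V(T)\times[m]$ of size at most $d$.
Suppose that $|N(A,B)|\leq\theta^{\ell(A\cup B)}$, and that $N(A,B)=0$ whenever
$\ell(A\cup B)<R$. Then
\begin{equation}
\norm{N}\leq C_3\sum_{\ell\geq R}(\ell+1)^{2d}\big(\theta\sqrt\beta\big)^\ell,
\end{equation}
where $C_3$ depends only on $d$, $m$ and $C$.
\end{lemma}

\begin{proof}
Root $T$ anywhere. The \emph{span} of a set $A$ is the union of the paths from
the vertices of $A$ to the root. Let $e(A)$ be its number of edges. We apply
the Schur test with $\omega(A)=\beta^{-e(A)/2}$.

Fix $A$ and $\ell$, and consider the sets $B$ with $\ell(A\cup B)=\ell$. Let
$n(B)$ be the number of edges that are in the span of $B$ but not in that of
$A$, and let $n'(B)$ be the number of edges for which the opposite holds. Every
edge of either kind separates a vertex of $A$ from a vertex of $B$. Hence
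$n(B)+n'(B)\leq\ell$, and
\begin{equation}\label{eqn:ratio}
\omega(B)/\omega(A)=\beta^{(n'(B)-n(B))/2}\leq\beta^{\ell/2-n(B)}.
\end{equation}

Now add the elements of $B$ to $A$ one at a time. The $j$-th element extends
the current span by a path of some length $n_j\leq\ell$, and the $n_j$ add up
to $n(B)$. This path starts at a vertex of the current span that lies between
the new element and a fixed element of $A$, so it is within distance $\ell$ of
the latter. The current span is a union of at most $2d$ paths of $T$. Thus
there are at most $2d(2\ell+1)$ choices for the starting vertex. Given that
vertex and $n_j$, there are at most $Cm\beta^{n_j}$ choices for the new
element. Therefore
\begin{equation}
\sum_{B\,:\,\ell(A\cup B)=\ell}\beta^{-n(B)}
\leq\sum_{k=1}^d\big(2d(2\ell+1)(\ell+1)Cm\big)^k\leq C_3(\ell+1)^{2d}.
\end{equation}
Combine this with~\eqref{eqn:ratio}, multiply by $\theta^\ell$, and sum over
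$\ell\geq R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Assume that $\epsilon\leq1$. Let $m=\lceil\log_2q\rceil$, let $d'=dm$, and let
$\tau=\epsilon/(2m+2)$.

We first move below the critical rate. Replace every $\mu_{uv}$ by
$(1-\tau)\mu_{uv}+\tau\,\mu_u\otimes\mu_v$. This multiplies every $K_e$ by
$1-\tau$. Put $\theta=(1-\tau/2)/\sqrt\beta$. The new local solution satisfies
$|K_P|\leq C_1\theta^\ell$ on all paths of length $\ell\leq g$, where $C_1$
depends only on $C$ and $\tau$. Moreover, $\theta\sqrt\beta<1$.

Next we pass to Boolean variables, indexed by $I=V\times[m]$. Fix an injective
encoding of $[q]$ into $\{-1,1\}^m$, and a decoding map from $\{-1,1\}^m$ to
$[q]$ that inverts it. On a subtree $T$ of $G$, sample the Markov field, encode
the value of each vertex, and flip each bit independently with probability
$\tau$. Let $\E_T$ denote expectation over the resulting bits. These laws are
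compatible with passing to smaller subtrees.

Let $R\geq1$ be a constant to be chosen, and assume that $g\geq2R$. Suppose
that the vertices of a non-empty set $U\subseteq I$ lie in a subtree of $G$
with at most $R$ edges. By the girth assumption there is a unique smallest such
subtree, and we define $\kappa_L(U)$ to be the cumulant of the bits in $U$ on
that subtree. For all other $U$ we put $\kappa_L(U)=0$. Let $L$ be the
functional of degree $2d'$ with these cumulants.

Let $H$ be the graph on $I$ in which two distinct variables are adjacent if
their vertices are within distance $R$ in $G$. Its maximum degree is at most
$\Delta=m\sum_{\ell=0}^RC\beta^\ell$. By~\eqref{eqn:cumulants}, $L$ satisfies
condition~1 of Theorem~\ref{thm:lifting}. The following claim gives
condition~2.

\begin{claim}\label{claim:local}
There is a choice of $R$, depending only on $q$, $d$, $\beta$, $C$ and
$\epsilon$, such that the following holds for every $r\geq1$. If
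$g\geq(2r+1)R$, then $L(f^2)\geq0$ for every $f$ of degree at most $d'$ whose
variables lie in a ball of radius $r$ of $H$.
\end{claim}

\begin{proof}
The variables of $f$ are attached to a ball $T$ of radius $rR$ in $G$. By the
girth assumption $T$ is a tree, and every path of $G$ of length at most $R$
between two vertices of $T$ lies in $T$. From now on we consider only variables
attached to $T$, and we compute $\ell(\cdot)$ in $T$. Let $\kappa_T$ denote the
cumulants of $\E_T$. Then $\kappa_L(U)=\kappa_T(U)$ if $\ell(U)\leq R$, and
$\kappa_L(U)=0$ otherwise. Let $\Gamma_L$ and $\Gamma_T$ be the Gram matrices
of $L$ and $\E_T$, each defined with its own Wick polynomials. The constants
below do not depend on $T$, $R$ or $r$.

We start with a lower bound on $\Gamma_T$. Given the Markov field $X$, the bits
are independent, and each has variance $s=4\tau(1-\tau)\leq1$. Expanding a
polynomial $p$ of degree at most $d'$ around the conditional means gives
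\begin{equation}
\E_T[p^2\mid X]=\sum_Ss^{|S|}\,\E_T[\partial_Sp\mid X]^2.
\end{equation}
By Jensen's inequality, $\E_T[p^2]\geq s^{d'}\sum_S\E_T[\partial_Sp]^2$. In
view of~\eqref{eqn:gram}, this says that
\begin{equation}\label{eqn:margin}
\Gamma_T\succeq s^{d'}\,\Id.
\end{equation}

Now we compare cumulants. The joint moments of distinct bits are those of
their conditional means, and each of these is a function of one $X_v$ with
values in $[-1,1]$. By Lemma~\ref{lem:treecumulant}, both $|\kappa_T(U)|$ and
$|\kappa_L(U)|$ are at most $C_2\theta^{\ell(U)}$ for $1\leq|U|\leq2d'$.

We need the same bound for lists with repetitions. For any functional, and for
non-empty $A$ and $B$ of size at most $d'$, the number $\kappa(A,B)$ is a
polynomial in the numbers $\kappa(U)$ with $U\subseteq A\cup B$. Up to renaming,
this polynomial depends only on $|A|$, $|B|$ and $|A\cap B|$. Split $A\cup B$
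into two non-empty parts in any way, and set $\kappa(U)=0$ for every $U$ that
meets both. Then the two parts are independent, so the polynomial vanishes
identically in the remaining variables. It follows that, if $|A\cup B|\geq2$,
the sets $U$ that occur in any one monomial form a connected hypergraph on
$A\cup B$. Their numbers $\ell(U)$ therefore add up to at least
$\ell(A\cup B)$. We conclude that
\begin{equation}
|\kappa_T(A,B)|\leq C_4\theta^{\ell(A\cup B)}\quad\text{ and }\quad
|\kappa_L(A,B)|\leq C_4\theta^{\ell(A\cup B)}
\end{equation}
for a constant $C_4$. This also holds when $|A\cup B|=1$. Furthermore,
$\kappa_T(A,B)=\kappa_L(A,B)$ if $\ell(A\cup B)\leq R$.

View $\kappa_T$ and $\kappa_L$ as matrices indexed by the non-empty sets of
size at most $d'$. Since $\theta\sqrt\beta<1$, Lemma~\ref{lem:schur} shows that
both have norm at most a constant $C_5$. It also shows that
$\norm{\kappa_T-\kappa_L}\leq\delta_R$, where $\delta_R$ does not depend on $T$
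and tends to $0$ as $R$ grows.

Let $Y_k$ be the linear map that sends a vector $(z_S)$ to the tensor whose
entry at $(A_1,\ldots,A_k)$ is $z_{A_1\cup\cdots\cup A_k}$ if these non-empty
sets are pairwise disjoint and have total size at most $d'$, and is zero
otherwise. For $k\leq d'$, a set of size at most $d'$ has at most $(d')^{d'}$
ordered partitions into $k$ parts, so $\norm{Y_k}^2\leq(d')^{d'}$.
Fact~\ref{fact:diagram} says that
$\Gamma=\sum_{k=0}^{d'}\frac1{k!}Y_k^T\kappa^{\otimes k}Y_k$, for either
functional. Hence
\begin{equation}
\norm{\Gamma_T-\Gamma_L}\leq(d')^{d'}\sum_{k\geq1}\frac{kC_5^{k-1}}{k!}\,\delta_R
=(d')^{d'}e^{C_5}\delta_R.
\end{equation}
Choose $R$ so that the right-hand side is at most $s^{d'}$.
By~\eqref{eqn:margin} we get $\Gamma_L\succeq0$, and~\eqref{eqn:gram} gives
$L(f^2)\geq0$.
\end{proof}

Fix $R$ as in the claim, which also fixes $\Delta$. Let $r\geq1$ be given by
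Theorem~\ref{thm:lifting} for $d'$, $\Delta$ and $\tau$, and put $g=(2r+1)R$.
We obtain a pseudoexpectation $(L+\tau\,\E_\nu)/(1+\tau)$ of degree $2d'$ on
$\{-1,1\}^I$. Decoding each vertex turns it into a pseudoexpectation of degree
$2d$ on $[q]^V$.

On the $2m$ bits of an edge, $L$ agrees with the noisy Markov field. The
decoded marginal of that edge therefore differs from the original $\mu_{uv}$ by
at most $\tau$ for the first modification, $2m\tau$ for the flipped bits, and
$\tau$ for the mixture with $\nu$. The total is $\epsilon$, and the proof of
Theorem~\ref{thm:main} is complete.

\section{Sparse Random Graphs}\label{sec:random}

In this section we apply Theorem~\ref{thm:main} to cuts, colourings and
independent sets. In the first two subsections $D\geq3$ is an integer and
$\rho=2\sqrt{D-1}$. We rely on the following theorem.

\begin{theorem}[\cite{Friedman08,Bordenave20}]\label{thm:friedman}
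With probability $1-o(1)$, all eigenvalues of a uniformly random $D$-regular
graph on $n$ vertices, except for one copy of $D$, are at most $\rho+o(1)$ in
absolute value.
\end{theorem}

\subsection{Equitable partitions}

A \emph{type} is an irreducible $q\times q$ matrix $B$ of non-negative integers
with row sums $D$, for which there is a distribution $\pi$ on $[q]$ with
$\pi_aB_{ab}=\pi_bB_{ba}$. Its eigenvalues are real, and $D$ is a simple
eigenvalue. We call $B$ \emph{Ramanujan} if all its other eigenvalues lie in
$[-\rho,\rho]$.

In a colouring of a graph by $[q]$, a vertex of colour $a$ is \emph{balanced}
if it has exactly $B_{ab}$ neighbours of colour $b$, for every $b$. A colouring
in which all vertices are balanced is an equitable partition. An
\emph{$\epsilon$-partition of type $B$} is a pseudoexpectation on colourings,
of degree at least $2(D+1)$, such that:
\begin{enumerate}\itemsep=0pt
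\item its marginal on every edge is within $\epsilon$ of the distribution
  $\pi_aB_{ab}/D$,
\item every vertex of degree $D$ is balanced with probability at least
  $1-\epsilon$.
\end{enumerate}
The next theorem determines which types SOS believes in. Its second part is the
standard spectral argument, and it shows that for these local solutions the
hypothesis of Theorem~\ref{thm:main} is exactly the right one.

\begin{theorem}\label{thm:equitable}
Let $B$ be a type.
\begin{enumerate}\itemsep=0pt
\item If $B$ is Ramanujan, then for every $d>D$ and every $\epsilon>0$ there is
  a $g$ such that every graph of maximum degree at most $D$ with no cycle of
  length at most $g$ has an $\epsilon$-partition of type $B$ and degree $2d$.
\item If $B$ is not Ramanujan, then there is an $\epsilon>0$ such that no
  $D$-regular graph whose non-trivial eigenvalues are at most $\rho+\epsilon$
  in absolute value has an $\epsilon$-partition of type $B$.
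\end{enumerate}
\end{theorem}

\begin{proof}
For part~1, give each vertex $D$ ports, and attach its edges to distinct ports.
The \emph{state} of a vertex consists of a colour $a$ and a labelling of its
ports by colours in which each $b$ is used $B_{ab}$ times. Under $\mu_v$, the
colour has law $\pi$ and the labelling is uniform. Under $\mu_{uv}$, the pair
of colours $(a,b)$ has law $\pi_aB_{ab}/D$. Given this pair, the two labellings
are independent and uniform, subject to the condition that at each end the port
of $uv$ carries the colour of the other end. Since $\pi_aB_{ab}=\pi_bB_{ba}$,
this is a local solution. At most $2(D-1)^\ell$ paths of length $\ell$ start at
any vertex, so we take $\beta=D-1$.

Let $a_0,\ldots,a_\ell$ be the colours along a path $P$. The pairs
$(a_{t-1},a_t)$ form a Markov chain on $\{(a,b):B_{ab}>0\}$. It has stationary
distribution $\pi_aB_{ab}/D$ and transition operator
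\begin{equation}
(\mathcal{T}F)(a,b)=\frac1{D-1}\Big(\sum_cB_{bc}F(b,c)-F(b,a)\Big).
\end{equation}
The state of the first vertex of $P$ determines $(a_0,a_1)$, and the state of
the last vertex depends on the earlier states only through
$(a_{\ell-1},a_\ell)$. So $|K_P|$ is at most twice the largest distance of this
chain from stationarity after $\ell-1$ steps.

We compute the spectrum of $\mathcal{T}$. The functions of the form
$h_1(a)+h_2(b)$ form an invariant subspace. On the quotient by this subspace,
$\mathcal{T}$ acts as $-1/(D-1)$ times the involution that exchanges $a$ and
$b$, so its eigenvalues there are among $\pm1/(D-1)$. On the subspace,
$\mathcal{T}$ is induced by the map
\begin{equation}
(h_1,h_2)\mapsto\Big(-\frac{h_2}{D-1},\ h_1+\frac{Bh_2}{D-1}\Big).
\end{equation}
The eigenvalues of this map are the roots of $(D-1)z^2-\lambda z+1$, as
$\lambda$ ranges over the eigenvalues of $B$. For $\lambda=D$ the roots are $1$
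and $1/(D-1)$. For $|\lambda|\leq\rho$ both roots have modulus $(D-1)^{-1/2}$.
Thus $1$ is a simple eigenvalue of $\mathcal{T}$, and all other eigenvalues
have modulus at most $\beta^{-1/2}$. By the Jordan normal form,
$|K_P|\leq C(\ell+1)^C\beta^{-\ell/2}$ for a constant $C\geq2$ that depends
only on $B$.

Apply Theorem~\ref{thm:main} with error $\epsilon/D$, and keep only the colour
of each state. The edge marginals are as required. A vertex of degree $D$ is
balanced unless one of its ports disagrees with the colour of the corresponding
neighbour. Each port does so with probability at most $\epsilon/D$, and the
union bound is valid because $d\geq D+1$.

For part~2, let $Bh=\lambda h$, where $\lambda\neq D$, $|\lambda|>\rho$ and
$\sum_a\pi_ah(a)^2=1$. Let $A$ be the adjacency matrix of the graph, which has
$n$ vertices. For a colouring $x$, let $F$ be the vector with $F_v=h(x_v)$. If
$v$ is balanced, then $(AF)_v=\lambda F_v$. So an $\epsilon$-partition
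satisfies $\pE\,|(A-\lambda\Id)F|^2=O(\epsilon n)$ and
$\pE\,|F|^2\geq(1-O(\epsilon))n$, with constants that depend only on $B$. On
the other hand, if $\epsilon\leq(|\lambda|-\rho)/2$, then
$(A-\lambda\Id)^2\succeq c^2\,\Id$ for
$c=\min\{D-\lambda,(|\lambda|-\rho)/2\}$. Hence
$|(A-\lambda\Id)F|^2-c^2|F|^2$ is a sum of squares of functions of degree one.
For small $\epsilon$ this is a contradiction.
\end{proof}

\subsection{Cuts, colourings and independent sets}

Let $\cut_{q,d}(G)$ be the largest pseudoexpected fraction of edges whose ends
have different colours, over the pseudoexpectations of degree $2d$ on $[q]^V$.
Let $\ind_d(G)$ be the largest value of $\pE[\sum_vx_v]/|V|$, over the
pseudoexpectations of degree $2d$ on $\{0,1\}^V$ that satisfy $\pE[x_ux_vF]=0$
for every edge $uv$ and every $F$ of degree at most $2d-2$. These are the SOS
values of maximum $q$-cut and of independent set.

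\begin{corollary}\label{cor:regular}
Fix $D\geq3$, $q\geq2$ and $d\geq1$, and let $G$ be a uniformly random
$D$-regular graph on $n$ vertices. With probability $1-o(1)$ the following
hold.
\begin{enumerate}\itemsep=0pt
\item If $(q-1)\rho\leq D$, which is always the case for $q=2$, then
\begin{equation}
\frac{q-1}{D}\Big\lfloor\frac{D+\rho}{q}\Big\rfloor-o(1)\leq\cut_{q,d}(G)
\leq\frac{q-1}{D}\cdot\frac{D+\rho}{q}+o(1).
\end{equation}
\item Let $q\geq3$. If $D\leq(q-1)(4q-5)$, then $\cut_{q,d}(G)=1-o(1)$. If
  $D\geq4(q-1)^2-1$, then $\cut_{q,d}(G)\leq1-\Omega(1)$. For $q=3$ the two
  ranges are $D\leq14$ and $D\geq15$.
\item We have
\begin{equation}
\frac{\lfloor\rho\rfloor}{D+\lfloor\rho\rfloor}-o(1)\leq\ind_d(G)
\leq\frac{\rho}{D+\rho}+o(1).
\end{equation}
\end{enumerate}
The lower bounds hold for every sequence of $D$-regular graphs in which, for
each fixed $g$, only $o(n)$ edges lie on cycles of length at most $g$.
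\end{corollary}

\begin{proof}
The upper bounds are the usual eigenvalue bounds. Let $A$ be the adjacency
matrix of $G$. By Theorem~\ref{thm:friedman}, $A+\rho'\,\Id\succeq0$ for some
$\rho'=\rho+o(1)$. Evaluate this form at the vectors
$(\mathbf{1}[x_v=a]-1/q)_{v}$ and sum over $a\in[q]$. The result is a
degree-two proof that the fraction of edges cut is at most
$(q-1)(D+\rho')/(qD)$. This is bounded away from $1$ if $D\geq4(q-1)^2-1$,
because then $(q-1)^2\rho^2\leq(D+1)(D-1)<D^2$. For independent sets, evaluate
the form at $(x_v-\alpha)_v$ with $\alpha=\rho'/(D+\rho')$. This gives
$\pE[\sum_vx_v]\leq\alpha n$.

For the lower bounds, fix $\epsilon>0$. We apply part~1 of
Theorem~\ref{thm:equitable}, with a large enough degree, to the graph obtained
by deleting the edges that lie on cycles of length at most $g$. In a random
regular graph the expected number of these edges is bounded, so only $o(n)$ are
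deleted. It remains to choose the types.

For item~1, let $c=\lfloor(D+\rho)/q\rfloor$. Let $B$ have off-diagonal entries
$c$ and diagonal entries $D-(q-1)c$. The hypothesis gives $(q-1)c\leq D$. Since
$D\leq\rho^2$, it also gives $q\leq D/\rho+1\leq2\rho$, and so $c\geq1$. The
non-trivial eigenvalue $D-qc$ lies in $[-\rho,-\rho+q)$, which is contained in
$[-\rho,\rho]$. So $B$ is Ramanujan, and every remaining edge is cut with
probability at least $(q-1)c/D-\epsilon$.

For item~2, let $c=4q-5$ and $D_0=(q-1)c$. Let $B$ have off-diagonal entries
$c$ and zero diagonal. Its non-trivial eigenvalue is $-c$, and
$c^2\leq c(c+1)-4=4(D_0-1)$. So $B$ is a Ramanujan type with row sums $D_0$.
Theorem~\ref{thm:equitable} applies with $D_0$ in place of $D$, because $G$ has
maximum degree at most $D_0$.

For item~3, let $c=\lfloor\rho\rfloor$ and
$B=\big(\begin{smallmatrix}0&D\\c&D-c\end{smallmatrix}\big)$. Then
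$\pi_1=c/(D+c)$, and the non-trivial eigenvalue is $-c$. Let $y_v$ indicate
that $v$ has colour $1$, and compose the pseudoexpectation with the map
$x_v=y_v\prod_{u}(1-y_u)$, where $u$ ranges over the neighbours of $v$ in $G$.
Then $x_ux_v$ is identically zero for every edge of $G$. If no edge at $v$ was
deleted, then $\pE[x_v]\geq\pi_1-(D+1)\epsilon$. For all other vertices,
$\pE[x_v]\geq0$.

Since $\epsilon$ was arbitrary, the corollary follows.
\end{proof}

If $D=k^2+1$, then $\rho=2k$ and $D+\rho=(k+1)^2$. The bounds for independent
set then coincide, and so do those for maximum cut when $k$ is odd. For
instance, every constant degree of SOS has value $4/5\pm o(1)$ for maximum cut
on random $10$-regular graphs.

\subsection{Erd\H{o}s-R\'enyi graphs}

Theorem~\ref{thm:main} does not require regularity. Let $\Pi$ be a stochastic
$q\times q$ matrix that is reversible with respect to a positive distribution
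$\pi$. Suppose that all its eigenvalues, except for one copy of $1$, are at most
$\lambda$ in absolute value. The distribution $\pi_a\Pi_{ab}$ is the law of the
colours on an edge in the corresponding stochastic block model.

\begin{corollary}\label{cor:er}
Let $D\geq1$ be a real number with $D\lambda^2\leq1$, and fix $d\geq2$ and
$\epsilon>0$. With probability $1-o(1)$, the random graph $G(n,D/n)$ has a
pseudoexpectation of degree $2d$ whose marginal is within $\epsilon$ of
$\pi_a\Pi_{ab}$ on all but at most $\epsilon n$ edges.
\end{corollary}

\begin{proof}
Fix $0<\delta<\min\{\epsilon,1\}$, and let $\beta=D/(1-\delta/2)^2$. On every
edge, use the distribution
$(1-\delta/2)\pi_a\Pi_{ab}+(\delta/2)\pi_a\pi_b$. By reversibility, paths of
length $\ell$ then satisfy
$|K_P|\leq C((1-\delta/2)\lambda)^\ell\leq C\beta^{-\ell/2}$ for every large
enough constant $C$.

Given $C$, let $g$ be as in Theorem~\ref{thm:main} with error $\delta/2$. Call
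a vertex \emph{bad} if it lies on a cycle of length at most $g$, or if more
than $C\beta^\ell$ paths of some length $\ell\in[g]$ start at it. The expected
number of paths of length $\ell$ from a vertex is at most $D^\ell$. So a vertex
is bad with probability at most $C^{-1}\sum_{\ell\geq1}(D/\beta)^\ell+o(1)$.
The second moment of its degree is at most $D^2+D$. By the Cauchy-Schwarz
inequality, if $C$ and then $n$ are large enough, the expected number of edges
at bad vertices is at most $\delta^2n$. Hence, with probability at least
$1-\delta$, there are at most $\delta n$ such edges. Delete them and apply
Theorem~\ref{thm:main}. As $\delta$ can be taken arbitrarily small, the
probability of the conclusion tends to $1$.
\end{proof}

Three questions remain. The first is whether Theorem~\ref{thm:main} holds for
degree $n^\delta$ on random graphs. The second is whether its error can be
removed when $\mu$ has zero entries, which would show that SOS cannot refute
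$3$-colourability itself for $D\leq14$. The third is whether the independence
hypothesis in Theorem~\ref{thm:lifting} can be dropped for SA solutions of
linear level. That would extend the collapse of~\cite{AF23}, in a weaker
quantitative form, from graph isomorphism to all constraint satisfaction
problems.

\end{document}
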